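\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Asymptotic completeness]{Asymptotic completeness for operators with arbitrary polynomial symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scattering by short range potentials for an arbitrary real polynomial $P(D)$ depending on all the variables, without the Agmon--H\"ormander assumption that $P$ is simply characteristic. If the potential and its gradient are $\mathcal O(\ip{x}^{-1-\varepsilon})$, we prove that the wave operators are complete, that there is no singular continuous spectrum, and that the eigenvalues have only finitely many accumulation points. The Lipschitz condition is sharp on the H\"older scale: for every $\alpha<1$ we construct a polynomial on $\R^3$ and a compactly supported potential of class $C^\alpha$ for which the wave operators are not complete.
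\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a real polynomial of degree $m$ on $\R^n$, and let $H_0=P(D)$, $D=-i\nabla$, be the corresponding self-adjoint operator on $L^2(\R^n)$. We assume that $P$ depends on all the variables,
\begin{equation}\label{Lambda}
\Lambda(P):=\{\eta\in\R^n:\ \eta\cdot\nabla P\equiv0\}=\{0\}.
\end{equation}
Let $H=H_0+V$, where $V$ is real, measurable and of short range,
\begin{equation}\label{SR}
|V(x)|\le C\ip{x}^{-1-\varepsilon},\qquad \ip x=(1+|x|^2)^{1/2},\quad 0<\varepsilon\le1.
\end{equation}
The {\em wave operators}
\[
W_\pm f=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}f
\]
exist, since $\|Ve^{-itH_0}f\|=\mathcal O(|t|^{-1-\varepsilon})$ when $\hat f\in C_0^\infty(\{\nabla P\neq0\})$; see \cite{Hor76}. Here $\|\cdot\|$ is the norm of $L^2$. Their ranges lie in the absolutely continuous subspace $\Hc_{ac}(H)$. The problem of {\em asymptotic completeness} is to decide whether
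\begin{equation}\label{AC}
\Ran W_+=\Ran W_-=\Hc_c(H),
\end{equation}
where $\Hc_c(H)$ is the orthogonal complement of the eigenfunctions of $H$.

For elliptic operators \eqref{AC} is classical, see Agmon \cite{Ag}. The estimates of Agmon and H\"ormander \cite{AH} lead to a complete theory \cite[Chapter 14]{HorII} when $P$ is {\em simply characteristic}, that is,
\begin{equation}\label{SC}
\widetilde P(\xi):=\Big(\sum_\gamma|\partial^\gamma P(\xi)|^2\Big)^{1/2}\le C\big(1+|P(\xi)|+|\nabla P(\xi)|\big).
\end{equation}
Simon's extension \cite{Si} of the method of Enss requires $|P|+|\nabla P|\to\infty$, and simply characteristic operators were treated by Mourre's method by Arsu \cite{Ar}. These hypotheses already exclude $\xi_1^2\xi_2^2$ and $\xi_1\xi_2\xi_3$. The problem of going beyond them dates back at least to the work of Davies and Muthuramalingam \cite{DM} and Muthuramalingam \cite{Mu}, where particular classes of symbols were studied. For recent results on special non-elliptic symbols see \cite{Ko}. To our knowledge, \eqref{AC} has remained open for general $P$, even when $V\in C_0^\infty$, and no counterexample satisfying \eqref{Lambda} and \eqref{SR} has been found.

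The difficulty is that the velocity $\nabla P$ may tend to zero at infinity along every level set of $P$, as in an example of P\u aunescu and Zaharia \cite{PZ}. Waves of a fixed energy can then stay near the scatterer for an arbitrarily long time, and the potential may drive them to higher and higher frequencies.

We give a two-sided answer to the problem. First, for {\em every} $P$ satisfying \eqref{Lambda}, asymptotic completeness holds provided that $V$ is Lipschitz and
\begin{equation}\label{LipV}
|V(x)|+|\nabla V(x)|\le C\ip x^{-1-\varepsilon}\quad\text{a.e.}
\end{equation}
In this case $H$ has no singular continuous spectrum, and its eigenvalues can accumulate only at a finite set determined by $P$. These are Theorems \ref{thm_pp}, \ref{thm_sc} and \ref{thm_ac}. Second, the condition on the gradient cannot be omitted. By Theorem \ref{thm_ex}, for each $\alpha<1$ there are a polynomial on $\R^3$ satisfying \eqref{Lambda} and a compactly supported $V\in C^\alpha$ with $\Ran W_\pm\ne\Hc_{ac}(H)$. Thus the Agmon--H\"ormander completeness theorem, which requires no smoothness of $V$, is false without \eqref{SC}, and one derivative of the potential restores it.

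The positive results rest on the differential inequality of Mourre \cite{Mo} and on Kato's theory of smooth operators. Our conjugate operator depends on the energy and comes from a vector field which is merely Lipschitz, so the argument has to avoid second commutators. The vector field is obtained from the selection theorem of Fefferman and Shvartsman \cite{FS}. The counterexample is related in spirit to Pearson's absorption at a local singularity \cite{Pe}, to Yafaev's additional scattering channels \cite{Ya}, and to the escape to high frequencies found by Colin de Verdi\`ere and Saint-Raymond \cite{CS} for operators of order zero.

Section 2 contains an embedding lemma, which takes the place of ellipticity, and two commutator estimates. The vector field is constructed in Section 3. It is applied to the eigenvalues in Section 4 and to the continuous spectrum in Section 5, and completeness is proved in Section 6. Section 7, which can be read independently, is devoted to the counterexample.

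\section{Weighted spaces and commutators}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Inner products are linear in the first argument. Let $H^{s,r}$ be the space with the norm
\[
\|u\|_{s,r}=\|\ip x^r\ip D^su\|.
\]
We shall use the following standard facts; see \cite[Chapter 18]{HorIII} for the underlying calculus. The dual of $H^{s,r}$ is $H^{-s,-r}$. The norms satisfy the interpolation inequality along segments in the $(s,r)$ plane. If $s\ge s'$ and $r\ge r'$, then $H^{s,r}\subset H^{s',r'}$, and the embedding is compact if both inequalities are strict. Symbols $a(x)$ and $b(D)$ lower $r$ and $s$, respectively, by their orders, with norms controlled by symbol seminorms, and $[a(x),b(D)]$ gains one derivative over $a(x)b(D)$.

Finally, $1=\sum_{j\ge0}\varphi_j$ is a standard dyadic partition of unity on $\R^n$, and $\Delta_j=\varphi_j(D)$. The first lemma is a quantitative relative of H\"ormander's compactness theorem \cite[Theorem 10.1.10]{HorII}.

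\begin{lem}\label{lem_emb}
For every $r>0$ there is $\delta>0$ such that
\[
\|u\|_{\delta,-r}\lesssim\|(H_0-i)u\|,\qquad u\in\Dc(H_0).
\]
\end{lem}

\begin{proof}
By \eqref{Lambda} and \cite[Proposition 10.2.9]{HorII}, $\widetilde P(\xi)\to\infty$ as $|\xi|\to\infty$. Since $R\mapsto\min_{|\xi|=R}\widetilde P(\xi)$ is semialgebraic, it follows that $\widetilde P(\xi)\gtrsim\ip\xi^{2m\sigma}$ for some $\sigma>0$. Let $Q$ be a cube of the unit lattice, with center $\xi_Q$. Then $\sup_Q|P|\asymp\widetilde P(\xi_Q)$, and the Remez inequality \cite{BG} gives
\[
|\{\xi\in Q:|P(\xi)|\le t\}|\lesssim\big(t/\sup\nolimits_Q|P|\big)^{1/m}.
\]
Hence $\int_Q(1+P^2)^{-1}d\xi\lesssim\ip{\xi_Q}^{-2\sigma}$. Put $f=(H_0-i)u$ and $u_1=\ip D^\sigma u$. By the Cauchy--Schwarz inequality, $\|1_Q(D)u_1\|_{L^\infty}\lesssim\|1_Q\hat f\|$.

Take $\phi$ with $\hat\phi\in C_0^\infty$ and $|\phi|\ge1$ on $[0,1]^n$. As $Q$ varies, the Fourier supports of $\phi(\cdot-y)1_Q(D)u_1$ have bounded overlap. Therefore $\|\phi(\cdot-y)u_1\|^2\lesssim\|f\|^2$, uniformly in $y$. Multiplying by $\ip y^{-2n}$ and summing over $y\in\mathbb Z^n$, we get $\|u\|_{\sigma,-n}\lesssim\|f\|$. It remains to interpolate with $\|u\|\le\|f\|$.
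\end{proof}

Fix $\chi\in C_0^\infty(\R^n)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and set $\chi_R=\chi(D/R)$, $R\ge2$.

\begin{lem}\label{lem_comm}
Let $\|U\|_{W^{1,\infty}}\le1$, $r>0$, $w=\ip x^{-r}$, and $u,v\in\Sc$. If $Y$ is a function with $\Lip Y\le1$ and $\delta>0$, then
\begin{equation}\label{comm1}
|\ip{[wUw,Y(D)]u,v}|\lesssim\|u\|_{\delta,-r}\|v\|_{\delta,-r}+\|u\|_{\delta,-r}\|v\|+\|u\|\|v\|_{\delta,-r}.
\end{equation}
If $0<s<1/2$, then
\begin{equation}\label{comm2}
|\ip{[wUw,\chi_R]u,v}|\lesssim R^{2s-1}(\log R)\,\|u\|_{-s,-r}\|v\|_{-s,-r}.
\end{equation}
\end{lem}

\begin{proof}
Let $U_j=\Delta_jU$, so that $\|U_j\|_{L^\infty}\lesssim2^{-j}$. Divide the frequency space into cubes of side $2^j$. The operator $1_Q(D)[U_j,Y(D)]1_{Q'}(D)$ vanishes unless the cubes $Q,Q'$ are at distance $\mathcal O(2^j)$. In that case $Y$ differs from a constant by $\mathcal O(2^j)$ on $Q\cup Q'$. By Schur's lemma, $\|[U_j,Y(D)]\|\lesssim1$. Since $\Delta_aU_j\Delta_b=0$ for $j>\max(a,b)+3$, we obtain
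\begin{equation}\label{LP}
\|\Delta_a[U,Y(D)]\Delta_b\|\lesssim1+a+b.
\end{equation}
Thus $[U,Y(D)]$ is bounded from $H^{\delta}$ to $H^{-\delta}$. Next, $|\eta|\hat w(\eta)$ is integrable, so that
\[
[w,Y(D)]=(2\pi)^{-n}\int\hat w(\eta)e^{ix\cdot\eta}\big(Y(D)-Y(D+\eta)\big)d\eta
\]
is bounded on $L^2$. Now \eqref{comm1} follows from
\begin{equation}\label{Leib}
[wUw,Y(D)]=w[U,Y(D)]w+wU[w,Y(D)]+[w,Y(D)]Uw.
\end{equation}

To prove \eqref{comm2}, choose $a_0$ with $2^{a_0}\asymp R$ and $\Delta_a\chi_R=0$ for $a>a_0-3$. For $a,b\le a_0$, \eqref{LP} gives $\|\Delta_a[U,\chi_R]\Delta_b\|\lesssim R^{-1}\log R$. For $a>a_0$ this operator equals $\Delta_aU\chi_R\Delta_b$. It vanishes unless $b\le a_0-3$, and then its norm is $\mathcal O(2^{-a})$. The case $b>a_0$ is symmetric. Summing with the weights $2^{s(a+b)}$, we find
\[
\|[U,\chi_R]\|_{H^{-s}\to H^s}\lesssim R^{2s-1}\log R.
\]
The functions $R^{1-2s}(\chi(\xi/R)-1)$ form a bounded family of symbols of order $1-2s$. Hence $[w,\chi_R]:H^{-s,-r}\to H^s$ has norm $\mathcal O(R^{2s-1})$. As $U$ is bounded on $H^s$, \eqref{Leib} yields \eqref{comm2}.
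\end{proof}

\section{Existence of Lipschitz vector fields}

We shall move the level sets of $P$ by a globally Lipschitz vector field. Lipschitz fields along which a given function has a bounded logarithmic derivative are familiar from the stratification theory of Mostowski \cite{Mos} and Parusi\'nski \cite{Pa}, and Proposition \ref{prop_X} below is a statement of this kind which is uniform at infinity. We give a direct proof based on the following result \cite[Theorem 1.1]{FS}.

\begin{thm}[Fefferman--Shvartsman]\label{thm_FS}
Let $F(\xi)\subset\R^n$ be non-empty compact convex sets indexed by the points $\xi$ of a metric space. Assume that on every subset with at most $2^n$ points there is a map $X$ with $X(\xi)\in F(\xi)$ and $\Lip X\le t$. Then there is such a map on the whole space with $\Lip X\le\gamma_nt$, where $\gamma_n$ depends only on $n$.
\end{thm}

We also use the Tarski--Seidenberg theorem, cell decomposition and semialgebraic choice, for which see \cite{vdD}. The next lemma is a consequence of the Puiseux theorem with parameters \cite{Paw}, and we recall the argument.

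\begin{lem}\label{lem_Pui}
Let $f$ be a semialgebraic function on $I\times(t_0,\infty)$, where $I$ is an open interval. After shrinking $I$ and increasing $t_0$, the function $f(\lambda,t)$ is analytic and $|\partial_\lambda f|\le A|f|$ for some constant $A$.
\end{lem}

\begin{proof}
By cell decomposition we may assume that $f$ is continuous. It satisfies $G(\lambda,1/t,f)=0$ for some square-free polynomial $G(\lambda,\sigma,y)\ne0$. The product of the leading coefficient and the discriminant of $G$ with respect to $y$ has the form $\sigma^jd(\lambda,\sigma)$, where $d(\lambda_0,0)\neq0$ for some $\lambda_0\in I$. Over a small complex polydisc about $(\lambda_0,0)$, with $\sigma=0$ removed, the roots of $G$ form a finite unramified covering. After a substitution $\sigma=\omega^q$ they become single-valued holomorphic functions, bounded by a power of $1/|\omega|$. By continuity, $f$ is one of them. Thus either $f=0$, or $f=t^ah(\lambda,t^{-1/q})$, where $h$ is holomorphic near $(\lambda_0,0)$ and $h(\cdot,0)\not\equiv0$. It suffices to restrict to a neighborhood of a real point where $h(\lambda,0)\ne0$.
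\end{proof}

\begin{prop}\label{prop_X}
There is a finite set $\Tc=\Tc(P)\subset\R$ with the following property. For every compact $J\subset\R\setminus\Tc$ there is $C$ such that for each $\lambda\in J$ one can find $X:\R^n\to\R^n$ with
\begin{equation}\label{X}
|X(\xi)|\le C|\xi|,\qquad\Lip X\le C,\qquad|X(\xi)\cdot\nabla P(\xi)-1|\le C|P(\xi)-\lambda|.
\end{equation}
\end{prop}

\begin{proof}
For $t\ge1$ consider the compact convex sets
\[
F_{\lambda,t}(\xi)=\{X\in\R^n:\ |X|\le t|\xi|,\ |X\cdot\nabla P(\xi)-1|\le t|P(\xi)-\lambda|\}.
\]
Let $N=2^n$. Call $(\lambda,t)$ good if for all $\xi^1,\dots,\xi^N\in\R^n$ there are vectors
\begin{equation}\label{good}
X^i\in F_{\lambda,t}(\xi^i)\quad\text{with}\quad|X^i-X^j|\le t|\xi^i-\xi^j|,\qquad1\le i,j\le N.
\end{equation}
The good pairs form a semialgebraic set, and a good pair remains good when $t$ increases.

We claim that all but finitely many $\lambda$ belong to a good pair. Otherwise, there is an interval $I$ such that no point of $I\times(1,\infty)$ is good. By semialgebraic choice there are semialgebraic maps $\xi^i(\lambda,t)$ on this set for which \eqref{good} has no solution. Apply Lemma \ref{lem_Pui} successively to the coordinates of $\xi^i$, to the coordinates of $\xi^i-\xi^j$, and to the functions $P(\xi^i)-\lambda$. For $\lambda$ in a smaller interval and all large $t$, the vectors $X^i=\partial_\lambda\xi^i$ then satisfy
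\[
|X^i|\le A|\xi^i|,\qquad|X^i-X^j|\le A|\xi^i-\xi^j|,
\]
\[
|X^i\cdot\nabla P(\xi^i)-1|=|\partial_\lambda(P(\xi^i)-\lambda)|\le A|P(\xi^i)-\lambda|,
\]
with $A$ independent of $t$. For $t\ge A$ they solve \eqref{good}, which is a contradiction.

The semialgebraic function $\lambda\mapsto\inf\{t:(\lambda,t)\text{ is good}\}$ is therefore finite and continuous outside a finite set $\Tc$. Hence a single $t$ makes $(\lambda,t)$ good for all $\lambda\in J$, and Theorem \ref{thm_FS} applied to $F_{\lambda,t}$ gives \eqref{X}.
\end{proof}

\begin{rem}
In particular, $|\xi||\nabla P(\xi)|$ is bounded from below when $P(\xi)$ is close to a point outside $\Tc$. This consequence is known from \cite{KOS}. The Lipschitz bound is what allows us to commute $X(D)$ with the potential.
\end{rem}

\section{Discreteness of the point spectrum}

In Sections 4--6 we assume \eqref{Lambda} and \eqref{LipV}. Let $R(z)=(H-z)^{-1}$, let $E(\cdot)$ be the spectral measure of $H$, and put $\|u\|_H=\|(H-i)u\|$. By Lemma \ref{lem_emb} we can fix $0<\delta<1/2$ such that
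\begin{equation}\label{delta}
\|u\|_{2\delta,-\varepsilon/4}\lesssim\|u\|_H.
\end{equation}
Set $\|u\|_*=\|u\|_{\delta,-\varepsilon/2}$. The embedding $\Dc(H)\subset H^{\delta,-\varepsilon/2}$ is then compact.

\begin{prop}\label{prop_main}
Let $J\subset\R\setminus\Tc$ be compact. For $\lambda\in J$, $0<\tau\le1$ and $f\in\Sc$, the functions $u=R(\lambda+i\tau)f$ and $v=R(\lambda-i\tau)f$ satisfy
\begin{equation}\label{main}
|\ip{u,v}|\lesssim\|u\|_*\|v\|_H+\|u\|_H\|v\|_*+\tau\|u\|\|v\|+\|f\|_{1,1}(\|u\|+\|v\|),
\end{equation}
with a constant independent of $\lambda$, $\tau$ and $f$.
\end{prop}

\begin{proof}
The potential is a uniform limit of real functions in $C_0^\infty$ which satisfy \eqref{LipV} with a common constant. The corresponding $u$ and $v$ converge in $\Dc(H_0)$, and the constants below depend on $V$ only through \eqref{LipV}. We may therefore assume that $V\in C_0^\infty$.

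In this case $u,v\in\Sc$. Indeed, with $z=\lambda+i\tau$, difference quotients give $\partial_ju=R(z)(\partial_jf-(\partial_jV)u)$, and by induction all derivatives of $u$ are in $L^2$. Hence $u=(H_0-z)^{-1}(f-Vu)\in\Sc$, and similarly for $v$.

Let $X$ be given by Proposition \ref{prop_X}. Then
\[
X\cdot\nabla P=1+g\,(P-\lambda),\qquad\operatorname{div}X=d,
\]
where $g$ and $d$ are real and bounded, uniformly in $\lambda\in J$. Define on $\Sc$
\[
B=i\sum_lX_l(D)x_l-\tfrac12(g+d)(D),\qquad\text{so that}\quad\widehat{Bu}=-X\cdot\nabla\hat u-\tfrac12(g+d)\hat u.
\]
Integration by parts in $\xi$ shows that the formal adjoint is $B^*=-B-g(D)$, and that
\[
\ip{(H_0-\lambda)u,Bv}+\ip{Bu,(H_0-\lambda)v}=\ip{u,v}.
\]
Using $[x_l,X_l(D)]=i(\partial_lX_l)(D)$, we also get $\ip{Vu,Bv}+\ip{Bu,Vv}=\ip{Lu,v}$, where
\[
L=i\sum_l[x_lV,X_l(D)]+\tfrac12V(d-g)(D)+\tfrac12(d-g)(D)V.
\]
Add these two identities, and insert $(H-\lambda)u=f+i\tau u$ and $(H-\lambda)v=f-i\tau v$. The result is
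\[
\ip{u,v}+\ip{Lu,v}=\ip{B^*f,v}+\ip{u,B^*f}-i\tau\ip{g(D)u,v}.
\]
Here $\|B^*f\|\lesssim\|f\|_{1,1}$. Since $\ip x^\varepsilon x_lV\in W^{1,\infty}$, the estimate \eqref{comm1} with $r=\varepsilon/2$, together with \eqref{delta}, gives
\[
|\ip{Lu,v}|\lesssim\|u\|_*\|v\|_H+\|u\|_H\|v\|_*.
\]
This proves \eqref{main}.
\end{proof}

\begin{thm}\label{thm_pp}
Assume \eqref{Lambda} and \eqref{LipV}. Then every compact set $J\subset\R\setminus\Tc$ contains only finitely many eigenvalues of $H$, counted with multiplicity.
\end{thm}

\begin{proof}
Let $\lambda\in J$, $f\in\Sc$ and $\psi=E(\{\lambda\})f$. As $\tau\to0$, we have $\tau R(\lambda\pm i\tau)f\to\pm i\psi$ in $\Dc(H)$. Multiplying \eqref{main} by $\tau^2$ and passing to the limit, we obtain $\|\psi\|\lesssim\|\psi\|_*$. By density, this holds for all eigenfunctions with eigenvalues in $J$, with a common constant. An infinite orthonormal sequence of such eigenfunctions would tend to zero weakly in $\Dc(H)$, and hence in the norm $\|\cdot\|_*$. This is impossible.
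\end{proof}

\section{Absence of singular continuous spectrum}

Let $\Sigma$ be the union of $\Tc$ and the set of eigenvalues of $H$. By Theorem \ref{thm_pp}, it is closed and countable. In this section and the next we put
\[
s=\frac{1-\delta}2,\qquad r=\frac{1+\varepsilon}2.
\]
The fact that $s$ is strictly less than $1/2$ will be essential in Section 6.

\begin{prop}\label{prop_dens}
Let $J\subset\R\setminus\Sigma$ be compact, and set $E_{\lambda,\tau}=E([\lambda-\tau,\lambda+\tau])$. Then
\begin{equation}\label{dens}
\|E_{\lambda,\tau}f\|^2\lesssim\tau\|f\|_{s,r}^2,\qquad\lambda\in J,\quad0<\tau\le1.
\end{equation}
\end{prop}

\begin{proof}
Let
\[
a(\tau)=\sup_{\lambda\in J}\ \sup_{\|h\|=1}\|E_{\lambda,\tau}h\|_*.
\]
For each $\lambda\in J$, the projections $E_{\lambda,\tau}$ tend strongly to zero as $\tau\to0$. The compactness of the embedding $\Dc(H)\subset H^{\delta,-\varepsilon/2}$ and a finite covering of $J$ therefore show that $a(\tau)\to0$.

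For $0\ne f\in\Sc$ and $\lambda\in J$, put
\[
F(\tau)=\ip{R(\lambda+i\tau)f,f},\qquad y(\tau)=(|F(\tau)|+\|f\|^2)^{1/2}.
\]
With $u,v$ as in Proposition \ref{prop_main}, we have $F'=i\ip{u,v}$ and $\|u\|^2=\|v\|^2=\tau^{-1}\operatorname{Im}F$. In particular,
\begin{equation}\label{Ey}
\|E_{\lambda,\tau}f\|^2\le2\tau\,y(\tau)^2,\qquad\|u\|_H+\|v\|_H\lesssim\tau^{-1/2}y(\tau).
\end{equation}
Splitting $u$ by means of the projection $E_{\lambda,\tau^{1/4}}$, we find
\[
\|u\|_*\le a(\tau^{1/4})\|u\|+C\tau^{-1/4}\|f\|\lesssim\big(a(\tau^{1/4})+\tau^{1/4}\big)\tau^{-1/2}y(\tau),
\]
and the same bound holds for $v$. Thus \eqref{main} implies that, almost everywhere,
\[
|y'(\tau)|\le\frac{\beta(\tau)}\tau\,y(\tau)+C\tau^{-1/2}\|f\|_{1,1},\qquad\beta(\tau)=C\big(a(\tau^{1/4})+\tau^{1/4}\big).
\]
By Gronwall's inequality, for $0<\tau\le\tau_0\le1$,
\begin{equation}\label{Gron}
y(\tau)\lesssim\exp\Big(\int_\tau^1\frac{\beta(\sigma)}\sigma\,d\sigma\Big)\big(y(\tau_0)+\tau_0^{1/2}\|f\|_{1,1}\big).
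\end{equation}

We use \eqref{Gron} twice. Since $\beta(\sigma)\to0$ as $\sigma\to0$, the exponential is $\mathcal O(\tau^{-1/4})$. Taking $\tau_0=1$ and using \eqref{Ey}, we get $\|E_{\lambda,\tau}f\|\lesssim\tau^{1/4}\|f\|_{1,1}$. By duality and by \eqref{delta},
\[
\|E_{\lambda,\tau}h\|_{-1,-1}\lesssim\tau^{1/4}\|h\|,\qquad\|E_{\lambda,\tau}h\|_{2\delta,-\varepsilon/4}\lesssim\|h\|.
\]
Interpolation close to the second estimate gives $a(\tau)\lesssim\tau^\theta$ for some $\theta>0$. Consequently, the exponential in \eqref{Gron} is in fact bounded.

Now take $\tau_0=\|R(i)f\|/\|f\|_{1,1}\le1$. For $\tau_0\le\tau\le1$ the spectral theorem gives
\[
y(\tau)^2\lesssim\tau_0^{-1}\|R(i)f\|^2+\|f\|^2.
\]
Together with \eqref{Gron}, this shows that for all $0<\tau\le1$,
\begin{equation}\label{mult}
\tau^{-1}\|E_{\lambda,\tau}f\|^2\lesssim\|R(i)f\|\|f\|_{1,1}+\|f\|^2\lesssim\|f\|_{-2\delta,\varepsilon/4}\|f\|_{1,1}.
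\end{equation}
In the last step we used the dual form of \eqref{delta} and the inequality $\|f\|^2\le\|f\|_{-2\delta,0}\|f\|_{2\delta,0}$.

Finally, write $f=\sum_{j,l}f_{jl}$, where $f_{jl}=\Delta_j(\varphi_lf)$. For any $s',r'$ we have
\[
\|f_{jl}\|_{s',r'}\lesssim2^{j(s'-s)+l(r'-r)}\|f\|_{s,r}.
\]
Hence \eqref{mult} yields $\|E_{\lambda,\tau}f_{jl}\|\lesssim\tau^{1/2}2^{-j\delta/2-3l\varepsilon/8}\|f\|_{s,r}$. Summation gives \eqref{dens} for $f\in\Sc$, and by density for $f\in H^{s,r}$.
\end{proof}

\begin{thm}\label{thm_sc}
Assume \eqref{Lambda} and \eqref{LipV}. Then $H$ has no singular continuous spectrum, and for every compact $J\subset\R\setminus\Sigma$,
\begin{equation}\label{Kato}
\int_{\R}\|e^{-itH}E(J)u\|_{-s,-r}^2\,dt\lesssim\|u\|^2,\qquad u\in L^2.
\end{equation}
\end{thm}

\begin{proof}
By \eqref{dens}, the spectral measures of a dense set of vectors are absolutely continuous outside the countable set $\Sigma$. This proves the first assertion. The operator $G=\ip x^{-r}\ip D^{-s}E(J)$ satisfies $\|E(I)G^*\|^2\lesssim|I|$ for all intervals $I$. By Kato's characterization of smooth operators \cite[Theorem XIII.25]{RS}, this is equivalent to \eqref{Kato}.
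\end{proof}

\section{Asymptotic completeness: The Lipschitz case}

\begin{thm}\label{thm_ac}
Let $P$ be any real polynomial on $\R^n$ with $\Lambda(P)=\{0\}$, and let $V$ be a real Lipschitz function satisfying \eqref{LipV}. Then
\[
\Ran W_+=\Ran W_-=\Hc_{ac}(H)=\Hc_c(H).
\]
\end{thm}

\begin{proof}
The vectors $u=E(J)u$, with $J\subset\R\setminus\Sigma$ compact, are dense in $\Hc_c(H)$. Fix such a vector and put $u(t)=e^{-itH}u$. It suffices to show that $e^{itH_0}u(t)$ converges as $t\to\pm\infty$.

We first show that no part of $u(t)$ escapes to infinite frequency. We have
\[
\frac d{dt}\ip{\chi_Ru(t),u(t)}=i\ip{[V,\chi_R]u(t),u(t)}.
\]
Since $\ip x^{2r}V\in W^{1,\infty}$, we may use \eqref{comm2} and then \eqref{Kato}. This gives, for all $t$,
\begin{equation}\label{tight}
\begin{aligned}
\|(1-\chi_R)u(t)\|^2&\le\ip{(1-\chi_R)u(t),u(t)}\\
&\le\ip{(1-\chi_R)u,u}+CR^{-\delta}(\log R)\|u\|^2.
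\end{aligned}
\end{equation}
The right hand side is independent of $t$ and tends to zero as $R\to\infty$.

Choose a real $\phi\in C_0^\infty(\R\setminus\Tc)$ equal to $1$ on $J$. By Lemma \ref{lem_emb}, $V(H_0-i)^{-1}$ is compact, and hence so is $\phi(H)-\phi(H_0)$. As $u\in\Hc_{ac}(H)$, we have $u(t)\to0$ weakly. Therefore
\begin{equation}\label{cut}
\|u(t)-\phi(H_0)u(t)\|\to0,\qquad t\to\pm\infty.
\end{equation}

Set $u_R(t)=e^{itH_0}\phi(H_0)\chi_Ru(t)$. Multiplication by $V$ is bounded from $H^{-s,-r}$ to $H^{-s,r}$, and $\chi_R$ is bounded from $H^{-s,-r}$ to $H^{s,-r}$. Thus, for $h\in L^2$,
\[
|\ip{u_R'(t),h}|=|\ip{Vu(t),\chi_Re^{-itH_0}\phi(H_0)h}|\le C_R\|u(t)\|_{-s,-r}\|e^{-itH_0}\phi(H_0)h\|_{-s,-r}.
\]
The operator $H_0$ has no eigenvalues, so \eqref{Kato} with $V=0$ applies to the last factor. We obtain
\[
\|u_R(t_2)-u_R(t_1)\|^2\le C_R'\int_{t_1}^{t_2}\|u(t)\|^2_{-s,-r}\,dt.
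\]
By \eqref{Kato}, $u_R(t)$ converges as $t\to\pm\infty$ for each $R$. In view of \eqref{tight} and \eqref{cut}, so does $e^{itH_0}u(t)$.
\end{proof}

\section{Failure of completeness: The H\"older case}

We shall trap a wave in a groove which follows a parabola and shrinks as it approaches the vertex. The bending of the groove forces the frequency to become infinite at the vertex, and the wave needs an infinite time to travel this finite distance. The notation of Sections 2--6 is not retained.

\subsection{The operator and the potential}

Let $\nu\ge3$ be odd and let $k=3\nu+2$, which is also odd. Let
\[
q(z)=\sum_{j=0}^{2\nu}\binom{-1-1/k}{j}(z-1)^j,\qquad Y(z)=|z|^{1+1/k}q(z).
\]
Then $q>0$ on $\R$. Indeed, all terms are non-negative for $z\le1$, while $q(z)\ge z^{-1-1/k}$ for $z>1$ by Taylor's formula. Moreover, $Y-1=\mathcal O(|z-1|^{2\nu+1})$ near $1$, and $Y=\mathcal O(z^{2\nu+2})$ at infinity. We can therefore fix $C_0>0$ so that
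\begin{equation}\label{M}
M(z)=C_0(z-1)^{2\nu}(1+z^2)\quad\text{satisfies}\quad|Y-1|\le M/2.
\end{equation}
Define
\begin{equation}\label{P}
P(\xi)=M(\xi_1^k\xi_2)+b(\xi_1,\xi_2)\,\xi_3,\qquad b(\xi_1,\xi_2)=\xi_1^{k+1}q(\xi_1^k\xi_2)\ge0.
\end{equation}
If $\eta\cdot\nabla P\equiv0$, then $b$ is invariant under translations in the direction $(\eta_1,\eta_2)$. Its zero set is $\{\xi_1=0\}$, so $\eta_1=0$. Since $q$ is not constant, $\eta_2=0$, and then $\eta_3=0$. Thus $\Lambda(P)=\{0\}$.

\begin{rem}
On the curve $\xi=(t^{-1},t^k,\lambda t^{k+1})$ we have $P=\lambda$, and $\nabla P\to0$ as $t\to\infty$. This use of weights of opposite signs is modeled on the example in \cite{PZ}.
\end{rem}

Let $\psi\in C_0^\infty((-1,1))$ be even, with $0\le\psi\le1$ and $\psi=1$ on $[-1/2,1/2]$. Put
\begin{equation}\label{V}
V_+(x)=-x_3^{\nu-3/2}\,\psi(x_1)\,\psi\Big(\frac{x_2+2\sqrt{x_3}}{x_3^{\nu+3/2}}\Big)\psi(x_3),\qquad x_3>0,
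\end{equation}
and $V_+=0$ for $x_3\le0$. Our potential is $V(x)=V_+(x)+V_+(-x)$, and it has compact support.

For $x_3>0$ we have $|V_+|\le x_3^{\nu-3/2}$ and $|\nabla V_+|\lesssim x_3^{-7/2}$. Let $x_3'\le x_3$ and $x_3>0$. If $|x-x'|\ge x_3/2$, then $|V_+(x)-V_+(x')|\lesssim|x-x'|$. Otherwise this difference is bounded by a constant times $\min(x_3^{\nu-3/2},x_3^{-7/2}|x-x'|)$. It follows that
\begin{equation}\label{alpha}
V\in C^{\alpha_\nu}(\R^3),\qquad\alpha_\nu=\frac{2\nu-3}{2\nu+4}.
\end{equation}

In the slab $0<x_3<1/2$ we use the measure preserving coordinates
\[
y=(x_1,\,x_2+2\sqrt{x_3}),\qquad s=x_3,
\]
and we write $\rho=s^{-1/2}$ and $g=\rho^{-2\nu}$. Since $D_{x_3}=D_s+\rho D_{y_2}$, we have there
\begin{equation}\label{H}
H=b(D_y)D_s+h(s,0),\qquad h(s,p)=Q(D_y;s,p)-W(y;s),
\end{equation}
where
\[
Q(\eta;s,p)=M(\eta_1^k\eta_2)+b(\eta)(\rho^{k+1}p+\rho\eta_2),\qquad W=\rho^{3-2\nu}\psi(y_1)\psi(\rho^{2\nu+3}y_2).
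\]
We shall measure regularity in the parameters by the vector fields
\[
Z_1=\rho^{-\nu}s\partial_s,\qquad Z_2=\rho^{-\nu}\partial_p.
\]
The symbol $Z^j$ stands for any product of $j$ of these fields, acting with $y$ or $\eta$ fixed.

\subsection{The transversal ground state}

Put $\zeta=(\rho\eta_1,\rho^{-k}\eta_2)$ and $z=\eta_1^k\eta_2=\zeta_1^k\zeta_2$. Then
\begin{equation}\label{Q}
Q=M(z)+p\,\zeta_1^{k+1}q(z)+\zeta_1zq(z)=M(z)+Y(z)f_p(\zeta_2),
\end{equation}
where $f_p(\sigma)=(p+\sigma)|\sigma|^{-1-1/k}$ and the last expression is valid for $\zeta_2\ne0$. Let $1\le p\le4$. The function $f_p$ tends to $+\infty$ at $0$ and to $0$ at $\pm\infty$. It has a unique minimum, which is non-degenerate, at $\zeta_2^0=-(k+1)p$, with the value
\[
\mu(p)=-k(k+1)^{-1-1/k}p^{-1/k}\in(-1,0).
\]
Note that $\mu'>0$. Let $\zeta_1^0$ be the real solution of $(\zeta_1^0)^k\zeta_2^0=1$, and set $K=Q-\mu(p)$.

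\begin{lem}\label{lem_K}
There is $c_0>0$ such that, uniformly for $0<s\le1$ and $2\le p\le3$,
\begin{gather}
K\asymp(\zeta_1-\zeta_1^0)^{2\nu}+(\zeta_2-\zeta_2^0)^2\ \text{ if }|\zeta-\zeta^0|\le c_0,\qquad K\gtrsim1\ \text{ otherwise},\label{K1}\\
1+K\asymp1+M(z)+\rho^{k+1}b(\eta),\label{K2}\\
|Z^jK|\le C_j(K+g),\qquad j\ge0.\label{K3}
\end{gather}
\end{lem}

\begin{proof}
We prove the first two statements for all $s>0$ and $1\le p\le4$. By \eqref{M} and \eqref{Q},
\[
K=M+Y(f_p-\mu)+\mu(Y-1)\asymp M+Y(f_p-\mu).
\]
In particular $K\ge M/2$, also for $\zeta_2=0$ by continuity. If $K$ is small, then $z$ is close to $1$, then $\zeta_2$ is close to $\zeta_2^0$, and hence $\zeta$ is close to $\zeta^0$. Near $\zeta^0$ we have $K\asymp(z-1)^{2\nu}+(\zeta_2-\zeta_2^0)^2$ and $\partial z/\partial\zeta_1\neq0$. This gives \eqref{K1}.

By Young's inequality, $|\zeta_1z|q\le\frac12\zeta_1^{k+1}q+CY$. Since $Y\le1+M/2\le1+K$ and $\zeta_1^{k+1}q=\rho^{k+1}b$, \eqref{K2} follows from \eqref{Q}.

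For fixed $\eta$, the value of $z$ does not depend on the parameters, and $\zeta_1$ is a multiple of $\rho$. Hence \eqref{Q} and the bounds just obtained show that all derivatives of $K$ in $(\log s,p)$ are $\mathcal O(1+K)$. By \eqref{K2}, $1+K$ changes by a bounded factor when $(\log s,p)$ changes by a bounded amount. Thus each first derivative $K'$ satisfies
\[
0\le K+\sigma K'+C\sigma^2(1+K),\qquad|\sigma|\le1.
\]
Taking $\sigma=\pm(K/(1+K))^{1/2}$, we get $|K'|\lesssim K^{1/2}+K$. Therefore $|Z^1K|\lesssim g^{1/2}(K^{1/2}+K)\lesssim K+g$. For $j\ge2$ we have $|Z^jK|\lesssim g(1+K)\lesssim K+g$.
\end{proof}

Consider the self-adjoint operator $\Kc=h(s,p)-\mu(p)=K(D_y)-W$ on $L^2(\R^2)$. Let $W_0$ be $\rho^{3-2\nu}$ times the characteristic function of the rectangle $|y_1|\le1$, $|y_2|\le\rho^{-2\nu-3}$. Then $0\le W\le W_0$ and $|Z^jW|\le C_jW_0$.

\begin{lem}\label{lem_gap}
There are $\theta,C_1>0$ such that for all small $s$ and $2\le p\le3$,
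\begin{equation}\label{form}
W_0\le\tfrac12\big(K(D_y)+C_1g\big),
\end{equation}
and the spectrum of $\Kc$ in $(-\infty,-\theta g)$ consists of one simple eigenvalue $-\kappa$, with $2\theta g\le\kappa\le C_1g$.
\end{lem}

\begin{proof}
We pass, by a unitary dilation, to the variables $y'=(y_1/\rho,\rho^ky_2)$ dual to $\zeta$. In these variables $W_0$ is supported where $|y_1'|\le\rho^{-1}$ and $|y_2'|\le\rho^{\nu-1}$, and
\[
\int W\,dy'\asymp\int W_0\,dy'\asymp\rho^{1-\nu}.
\]
For $\tau>0$ let $B_\tau=W^{1/2}(K(D)+\tau g)^{-1}W^{1/2}$ and $e_\zeta=W^{1/2}e^{i\zeta\cdot y'}$. Then
\[
\ip{B_\tau f,f}=(2\pi)^{-2}\int\frac{|\ip{f,e_\zeta}|^2}{K+\tau g}\,d\zeta.
\]
Let $\|f\|=1$. By \eqref{K1} and Plancherel's theorem, the region $|\zeta-\zeta^0|>c_0$ contributes $\mathcal O(\rho^{3-2\nu})$. In the remaining region substitute $\zeta-\zeta^0=(\rho^{-1}a_1,\rho^{-\nu}a_2)$. The powers of $\rho$ cancel, and this region contributes an amount comparable to
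\begin{equation}\label{BS}
\int_{|\zeta-\zeta^0|\le c_0}\frac{|\ip{f,\tilde e_\zeta}|^2}{a_1^{2\nu}+a_2^2+\tau}\,da,\qquad\tilde e_\zeta=\frac{e_\zeta}{\|e_\zeta\|}.
\end{equation}
The size of the support of $W$ gives $\|\tilde e_\zeta-\tilde e_{\zeta^0}\|\le2|a|/\rho$. Also,
\[
\int_{\R^2}\frac{da}{a_1^{2\nu}+a_2^2+\tau}=C\tau^{-(\nu-1)/(2\nu)}<\infty.
\]
It follows that $\|B_\tau\|\le1/2$ when $\tau$ and $\rho$ are large. The same argument applies with $W_0$ in place of $W$, and this proves \eqref{form}.

If $f=\tilde e_{\zeta^0}$ and $\rho$ is large, then \eqref{BS} is at least $\frac12\int_{|a|\le1}(a_1^{2\nu}+a_2^2+\tau)^{-1}da$, which tends to infinity as $\tau\to0$. We can thus fix $\theta>0$ with $\|B_{2\theta}\|>1$ for all large $\rho$. On the other hand, if $f\perp e_{\zeta^0}$, then $|\ip{f,\tilde e_\zeta}|\le\min(1,2|a|/\rho)$. By dominated convergence, $\ip{B_\theta f,f}\to0$ as $\rho\to\infty$, uniformly in such $f$ and in $p$.

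By the Birman--Schwinger principle, the spectral subspace of $\Kc$ for $(-\infty,-\tau g)$ has the same dimension as that of $B_\tau$ for $(1,\infty)$. This dimension is at least one for $\tau=2\theta$ and at most one for $\tau=\theta$. The upper bound on $\kappa$ follows from \eqref{form}.
\end{proof}

Since $W$ is even, $\Kc$ commutes with the conjugation $u(y)\mapsto\overline{u(-y)}$. Let $\Phi(s,p)$ be a normalized ground state invariant under this conjugation. It is unique up to a sign, which we choose continuously. Let $\Pi$ be the orthogonal projection onto $\Phi$, and let $\mathcal R=(\Kc+\kappa)^{-1}(1-\Pi)$.

By \eqref{K2}, the domain $\Dc$ of $\Kc$ does not depend on $(s,p)$, and $\Kc:\Dc\to L^2$ is a smooth function of $(s,p)$. We give $\Dc$ the parameter dependent norm $\|u\|_\Dc=\|(1+K(D_y))u\|$. For a smooth function $F$ of the parameters, with scalar, vector or operator values, we write
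\[
F\in S(\rho^a)\quad\text{if}\quad\|Z^jF\|\le C_j\rho^a\ \text{ for all }j\ge0.
\]
The norm is taken after differentiation, at the same values of the parameters. Exponents add under products. By \eqref{K2}, $b(D_y)\in S(\rho^{-k-1})$ as an operator from $\Dc$ to $L^2$.

\begin{lem}\label{lem_sym}
We have $\kappa\in S(g)$, $\Phi\in S(1)$ with values in $\Dc$, and $\mathcal R\in S(g^{-1})$ as an operator from $L^2$ to $\Dc$.
\end{lem}

\begin{proof}
Fix a point $(s,p)$ and let $\Gamma$ be the circle of radius $\theta g/2$ about $-\kappa(s,p)$. We keep $\Gamma$ fixed when differentiating at this point. Put $A=(K(D_y)+g)^{1/2}$. By \eqref{form}, $A^2\le2\Kc+(C_1+1)g$. Together with Lemma \ref{lem_gap} and \eqref{K3}, this gives
\[
\|A(\Kc-w)^{-1}A\|\lesssim1\quad(w\in\Gamma),\qquad\|A^{-1}(Z^j\Kc)A^{-1}\|\le C_j.
\]
The derivative $Z^j(\Kc-w)^{-1}$ is a sum of products in which resolvents alternate with derivatives of $\Kc$. Since $\|A^{-1}\|^2\le g^{-1}$, its norm on $L^2$ is $\mathcal O(g^{-1})$.

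The same bound holds from $L^2$ to $\Dc$. This follows by induction on $j$, if we differentiate $(\Kc-w)(\Kc-w)^{-1}=1$ and use
\[
\|u\|_\Dc\lesssim\|(\Kc-w)u\|+\|u\|,\qquad\|Z^j\Kc\|_{\Dc\to L^2}\le C_j.
\]
Near the fixed point we have
\[
\Pi=\frac1{2\pi i}\oint_\Gamma(w-\Kc)^{-1}dw,\qquad\kappa\Pi=\frac1{2\pi i}\oint_\Gamma w(\Kc-w)^{-1}dw,
\]
so that $\Pi\in S(1)$ and $\kappa\Pi\in S(g)$, as operators from $L^2$ to $\Dc$. If $\Phi_0$ is the value of $\Phi$ at the fixed point, then
\[
\Phi=\frac{\Pi\Phi_0}{\|\Pi\Phi_0\|},\qquad\kappa=\ip{\kappa\Pi\Phi,\Phi},\qquad\mathcal R=\frac1{2\pi i}\oint_\Gamma\frac{(\Kc-w)^{-1}}{w+\kappa}\,dw.
\]
The three assertions follow in turn.
\end{proof}

The lowest eigenvalue of $h(s,p)$ is $e(s,p)=\mu(p)-\kappa(s,p)$. By Lemma \ref{lem_sym}, both $s\partial_se$ and $\partial_pe-\mu'(p)$ belong to $S(\rho^{-\nu})$. Hence, for small $s$, first order perturbation theory gives
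\begin{equation}\label{FH}
\rho^{k+1}\ip{b(D_y)\Phi,\Phi}=\partial_pe\asymp1.
\end{equation}
Fix a non-degenerate compact interval $I\subset\mu((2,3))$. For $\lambda\in I$ and small $s$, the equation $e(s,p)=\lambda$ has a unique solution $p=p(s,\lambda)\in(2,3)$. From now on we use $(s,\lambda)$ as parameters. The new fields $\rho^{-\nu}s\partial_s$ and $\rho^{-\nu}\partial_\lambda$ are combinations of $Z_1,Z_2$ with coefficients in $S(1)$, and conversely. So the classes $S(\rho^a)$ are unchanged. Moreover, $\partial_\lambda p\in S(1)$ and $\partial_\lambda p\asymp1$.

\subsection{Approximate solutions}

The next construction is an adiabatic expansion of high order, cf.\ \cite{Ne}, in which the corrections parallel to $\Phi$ are put into the phase. We abbreviate $b(D_y)$ to $b$.

\begin{prop}\label{prop_WKB}
There are $s_0\in(0,1/2)$ and functions $u_\lambda(s)=e^{i\varphi(s,\lambda)}a(s,\lambda)$, defined for $0<s\le s_0$ and $\lambda\in I$, such that
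\begin{equation}\label{quasi}
(H-\lambda)u_\lambda=e^{i\varphi}r.
\end{equation}
Here $a\in S(1)$ with values in $\Dc$, $\|a\|\asymp1$, and $r\in S(\rho^{-3k})$ with values in $L^2(\R^2)$. The phase $\varphi$ is smooth and complex valued, $\partial_s\varphi\in S(\rho^{k+1})$, and
\begin{equation}\label{phase}
\begin{gathered}
|e^{i\varphi}|^2\asymp\rho^{k+1},\qquad|\partial_\lambda^{1+j}\varphi|\le C_j\rho^{k-1+\nu j}\quad(j\ge0),\\
|\partial_\lambda\varphi|\gtrsim\rho^{k-1}\quad\text{for }s\le s_0/2.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Let $T=h(s,p(s,\lambda))-\lambda=\Kc+\kappa$, so that $T\Phi=0$ and $T\mathcal R=1-\Pi$. Starting with $a_0=\Phi$, define recursively
\[
F_j=bD_sa_j+\sum_{l=0}^j\gamma_l\,b\,a_{j-l},\qquad a_{j+1}=-\mathcal RF_j,
\]
where the scalar $\gamma_j$ is chosen so that $\ip{F_j,\Phi}=0$. This is possible by \eqref{FH}, and then $Ta_{j+1}=-F_j$. The operations $D_s$, $b$ and $\mathcal R$ change the exponent of $\rho$ by $\nu+2$, $-k-1$ and $2\nu$, respectively. These numbers add up to $-1$. By induction,
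\[
a_j\in S(\rho^{-j})\ \text{ in }\Dc,\qquad\gamma_j\in S(\rho^{\nu+2-j}),\qquad F_j\in S(\rho^{-2\nu-1-j})\ \text{ in }L^2.
\]
With $N=3k$, put
\[
a=\sum_{j=0}^Na_j,\qquad\gamma=\sum_{j=0}^{N-1}\gamma_j,\qquad\varphi=\int_{s_0}^s(\rho^{k+1}p+\gamma)\,ds'.
\]
By \eqref{H}, the equation \eqref{quasi} holds with
\[
r=Ta+b(D_s+\gamma)a=bD_sa_N+\sum_{\substack{l<N,\ j\le N\\ l+j\ge N}}\gamma_l\,b\,a_j\in S(\rho^{-N}).
\]

If $s_0$ is small, then $\|a\|\asymp1$ and $\ip{ba,a}\asymp\rho^{-k-1}$. Consider the flux $\mathcal J(s)=\ip{bu_\lambda,u_\lambda}\asymp\rho^{-k-1}|e^{i\varphi}|^2$. Since $h(s,0)$ is symmetric on $\Dc$,
\[
\mathcal J'=-2\operatorname{Im}\ip{(H-\lambda)u_\lambda,u_\lambda}=\mathcal O(\rho^{-N}|e^{i\varphi}|^2)=\mathcal O(\mathcal J).
\]
Hence $\mathcal J\asymp1$ on $(0,s_0]$, which is the first statement in \eqref{phase}.

Finally, $\partial_\lambda\gamma\in S(\rho^{2\nu+2})$ and $2\nu+2<k+1$. Thus $\partial_s\partial_\lambda\varphi=\rho^{k+1}\partial_\lambda p+\partial_\lambda\gamma$ belongs to $S(\rho^{k+1})$, and its real part is comparable to $\rho^{k+1}$ if $s_0$ is small. Integration in $s=\rho^{-2}$ gives the other two statements.
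\end{proof}

\subsection{Incompleteness of the wave operators}

\begin{thm}\label{thm_ex}
For every $0<\alpha<1$ there are a real polynomial $P$ on $\R^3$ with $\Lambda(P)=\{0\}$ and a real compactly supported $V\in C^\alpha(\R^3)$ such that both $\Ran W_+$ and $\Ran W_-$ are proper subspaces of $\Hc_{ac}(P(D)+V)$.
\end{thm}

\begin{proof}
Take $P$ and $V$ as above, with $\nu$ so large that $\alpha_\nu\ge\alpha$ in \eqref{alpha}. Let $0\ne\omega\in C_0^\infty$ be supported in the interior of $I$, and define
\[
v(t)=\psi(s/s_0)\int e^{-it\lambda}\omega(\lambda)u_\lambda\,d\lambda
\]
for $0<s<s_0$, and $v(t)=0$ in the rest of $\R^3$.

If $t$ is in a bounded set and $s$ is small, then $|\partial_\lambda\varphi-t|\gtrsim\rho^{k-1}$. By \eqref{phase}, each integration by parts in $\lambda$ gains a factor $\rho^{\nu-k+1}=\rho^{-2\nu-1}$. Hence $v$, $\partial_sv$ and $\partial_tv$ vanish to infinite order in $\Dc$ as $s\to0$, locally uniformly in $t$. It follows that no boundary term arises at $s=0$ when $P(D)$ is applied, and that $v\in C^1(\R;L^2)\cap C(\R;\Dc(H))$. We have
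\[
(H-i\partial_t)v=\int e^{-it\lambda}\omega(\lambda)\Big(\psi(s/s_0)e^{i\varphi}r+\big(D_s\psi(s/s_0)\big)bu_\lambda\Big)d\lambda.
\]
The second term in the bracket is supported in $s\ge s_0/2$. The first term and its first two $\lambda$-derivatives are $\mathcal O(\rho^{(k+1)/2+2(k-1)-3k})=\mathcal O(1)$ in $L^2(\R^2)$. Integrating by parts twice, we get $\|(H-i\partial_t)v\|_{L^2(\R^3)}\lesssim\ip t^{-2}$. Consequently, there are $v_\pm\in L^2(\R^3)$ with
\begin{equation}\label{asy}
\|v(t)-e^{-itH}v_\pm\|\lesssim\ip t^{-1},\qquad\pm t\ge0.
\end{equation}

The vectors $v_+$ and $v_-$ cannot both vanish. Otherwise \eqref{asy} would give $\int\|v(t)\|^2dt<\infty$, whereas by Plancherel's theorem in $t$ and \eqref{phase},
\[
\int_\R\|v(t)\|^2dt\gtrsim\int_0^{s_0/2}s^{-(k+1)/2}ds=\infty.
\]

Next, $v_\pm\in\Hc_{ac}(H)$. Indeed, let $f\in L^2$ vanish in a slab around the plane $x_3=0$. Then $t\mapsto\ip{v(t),f}$ is the Fourier transform of a function in $C_0^\infty$. By \eqref{asy}, $\ip{e^{-itH}v_\pm,f}$ is square integrable on a half-line. A finite complex measure whose Fourier transform has this property is absolutely continuous. To see this, subtract an $L^2$ function so that the transform vanishes on the half-line, multiply by the appropriate one of $(\lambda\pm i)^{-1}$, and apply the theorem of F. and M. Riesz. Thus the singular part of $v_\pm$ is orthogonal to all such $f$, and it is zero by density.

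Furthermore, $v_\pm\perp\Ran W_\pm$. After a Fourier transformation in $(x_1,x_2)$, the group $e^{-itH_0}$ acts, up to a phase factor, as the translation in $x_3$ by $tb(\xi_1,\xi_2)$. Since $b>0$ almost everywhere, the norm of $e^{-itH_0}f$ over the slab $0<x_3<1$ tends to zero for every $f\in L^2$. The functions $v(t)$ are bounded in $L^2$ and supported in this slab. Therefore
\[
\ip{v_\pm,W_\pm f}=\lim_{t\to\pm\infty}\ip{v(t),e^{-itH_0}f}=0.
\]

We have shown that at least one of the two ranges is a proper subspace of $\Hc_{ac}(H)$. Since $V$ is even, the conjugation $f(x)\mapsto\overline{f(-x)}$ commutes with $H_0$ and $H$. It preserves $\Hc_{ac}(H)$ and interchanges $\Ran W_+$ and $\Ran W_-$, so both ranges are proper.
\end{proof}

\end{document}
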